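\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb{R}^{N}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fr}{F_{\rm reg}}
\newcommand{\Be}{\mathcal{B}}
\newcommand{\lu}{\underline{u}}
\newcommand{\uu}{\overline{u}}
\newcommand{\vare}{\varepsilon}

\begin{document}
\title[Uniqueness of large solutions]{A necessary and sufficient condition for the uniqueness of large solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the bounded domains $\Omega\subset\rn$ in which uniqueness holds for boundary blow-up problems modelled on
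$$
\begin{cases}
\Delta u=u^{q} & \text{in}\ \Omega,\\
u=+\infty & \text{on}\ \partial\Omega,
\end{cases}
$$
with $q>1$. If a solution exists, it is unique exactly when removing the irregular boundary points from $\rn\setminus\Omega$ leaves its $C_{2,q'}$-capacity unchanged in every open set. Otherwise there are infinitely many solutions. In particular, every domain which is regular for the Laplacian carries exactly one solution. The results hold for a class of convex nonlinearities that includes $e^{u}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study the boundary blow-up problem
\begin{equation}\label{P}
\begin{cases}
\Delta u=f(u) & \text{in}\ \Omega,\\
u(x)\to+\infty & \text{as}\ x\to\partial\Omega,
\end{cases}
\end{equation}
in an arbitrary bounded domain $\Omega\subset\rn$, $N\geq2$. The model is $f(t)=t^{q}$, $q>1$. In general we assume that
\begin{equation}\label{f}
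\begin{gathered}
f\in C^{1}([0,\infty))\ \text{is convex, and for some $s>1$}\\
f(t)/t^{s}\ \text{is positive and nondecreasing on}\ (0,\infty).
\end{gathered}
\end{equation}
The equation $\Delta u=e^{u}$ reduces to this setting (see Remark \ref{exp}).

Solutions of \eqref{P}, known as large solutions, go back to Bieberbach, Keller and Osserman (\cite{bi,ke,os}). They arise in conformal geometry (\cite{ln}) and in the study of super-Brownian motion (\cite{lg}). For powers, the domains in which a large solution \emph{exists} are characterized by a Wiener test, due to Dhersin and Le Gall for $q=2$ and to Labutin in general (\cite{dl,la}).

For \emph{uniqueness} the literature provides sufficient conditions. When $f(t)=t^{q}$, uniqueness holds in smooth domains (\cite{ln,bm}) and if $\partial\Omega$ is locally a continuous graph (\cite{mv97}). V\'eron \cite{ve} showed that $\partial\Omega=\partial\overline\Omega$ is enough if $(N-2)q<N$. For $q=2$, Le Gall \cite[Chapter VI]{lg} used a density condition on the Newtonian capacity of the complement. The closest work to ours is that of Marcus and V\'eron \cite{mv09}, for $(N-2)q\geq N$. They prove two-sided capacitary estimates for the maximal solution and show that it is a supremum of solutions with measure data. They deduce uniqueness when, roughly speaking, the exterior of $\Omega$ is dense in its complement for the fine topology of the Bessel capacity $C_{2,q'}$. For other nonlinearities we refer to \cite{mv03,lmv}, and to \cite{kim} for a recent result in arbitrary domains under an assumption on a solution. To our knowledge, no necessary and sufficient condition has been found, even for $q=2$.

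Here we give such a condition. Let $I$ be the set of points of $\partial\Omega$ which are irregular for the classical Dirichlet problem, and set
$$
F=\rn\setminus\Omega,\qquad \Fr=F\setminus I.
$$
Let $\cp$ be the capacity associated with $f$ in Section \ref{s2}; for $f(t)=t^{q}$ it is a constant multiple of $C_{2,q'}$. We prove that, \emph{if \eqref{P} has a solution, then the solution is unique if and only if}
\begin{equation}\label{C}
\cp(O\cap\Fr)=\cp(O\cap F)\quad\text{for every open set}\ O\subset\rn,
\end{equation}
\emph{and that otherwise there are infinitely many solutions} (Theorems \ref{uni} and \ref{non}). This has the following consequences.
\begin{itemize}
\item Every Dirichlet regular domain carries exactly one large solution.
\item For $u^{q}$ with $(N-2)q<N$, and for $e^{u}$ in the plane, uniqueness holds if and only if the regular points are dense in $\partial\Omega$.
\item For $u^{q}$ with $(N-2)q\geq N$, uniqueness is decided by a Wiener test, and the condition $\partial\Omega=\partial\overline\Omega$ is not sufficient.
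\end{itemize}

Our starting point is the method used by Orsina and Petitta \cite{op} for the singular equation $-\Delta u=\mu u^{-\gamma}$. They obtain barriers from below by comparison with problems having tamer data, and they reach general diffuse measures through the monotone approximation of Dal Maso and of Baras and Pierre (\cite{dm,bp}). There is no measure in \eqref{P}, but we are free to place one on $F$. A diffuse measure is an increasing limit of measures with bounded potential, and these generate barriers lying below every large solution. We optimize over all such barriers. The dual problem yields a potential which is large on $\Fr$, and under \eqref{C} this potential bounds the maximal solution from \emph{above}. When \eqref{C} fails, measures concentrated on $I$ produce further solutions.

Several tools are borrowed. The upper capacitary estimate and the splitting into annuli follow \cite{bp,la,mv09}, and the convexity argument which ends Section \ref{s4} is due to Marcus and V\'eron (see \cite{mv09,mvb}). For supercritical powers, the sufficiency of \eqref{C} could also be reached by combining our barriers with \cite{mv09}. The duality argument treats all $f$ as in \eqref{f} at once.

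Section \ref{s2} collects the preliminaries. In Section \ref{s3} we state the uniqueness theorem and establish the estimates on which it rests, and in Section \ref{s4} we prove it. Section \ref{s5} contains the converse. The last section makes the criterion explicit for powers and for the exponential.

\section{Some preliminaries on measures and capacities}\label{s2}

\subsection{Diffuse measures and regular points}
Given a ball $B$, we write $G$ for its Green function, $G_{x}=G(x,\cdot)$, and $G\mu$ for the Green potential of a measure or a function $\mu$. Measures are finite, nonnegative and compactly supported in $B$. The word \emph{polar} always has its classical meaning, and a measure is \emph{diffuse} if it vanishes on polar sets. The classical facts used in this subsection can be found in \cite{ag}.

A measure with bounded potential is diffuse, and every nonpolar Borel subset of $B$ contains the support of a nonzero diffuse measure. We use monotone approximation in the following well known form.

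\begin{lemma}\label{mono}
A diffuse measure is the increasing limit of measures with bounded potential. If instead $\mu$ is carried by a polar set, then $G\mu=\infty$ $\mu$-a.e.
\end{lemma}
\begin{proof}
Let $\mu_{n}$ be the restriction of $\mu$ to $\{G\mu\leq n\}$. Then $G\mu_{n}\leq n$ by the Maria--Frostman principle. If $\mu$ is diffuse, then $\mu_{n}\uparrow\mu$, because $\{G\mu=\infty\}$ is polar. If $\mu$ is carried by a polar set, then $\mu_{n}=0$, because $\mu_{n}$ is diffuse.
\end{proof}

Compact polar sets are Lebesgue null, do not disconnect a domain, and are removable for bounded sub- and superharmonic functions. A polar subset of the boundary can be ignored in the maximum principle for bounded subharmonic functions.

The set $I$ is polar and $\sigma$-compact, and $F$ is not thin at any point of $\Fr$. Hence, if $p$ is superharmonic and $\varphi$ is continuous in an open set $O$, then
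\begin{equation}\label{fine}
p\geq\varphi\ \text{on $O\cap F$ outside a polar set}\quad\Longrightarrow\quad p\geq\varphi\ \text{on}\ O\cap\Fr.
\end{equation}

\subsection{The capacity associated with $f$}
Let $f^{*}(\tau)=\sup_{t\geq0}(t\tau-f(t))$ for $\tau\geq 0$. By \eqref{f}, $f^{*}$ is finite, convex and positive on $(0,\infty)$, and $f^{*}(\tau)/\tau$ tends to $0$ at $0$ and to $\infty$ at $\infty$. Since $f(\lambda t)\geq\lambda^{s}f(t)$ for $\lambda\geq1$, we also have
\begin{equation}\label{d2}
f^{*}(\Lambda\tau)\leq\Lambda^{s'}f^{*}(\tau)\quad\text{for}\ \Lambda\geq1,\qquad s'=\frac{s}{s-1}.
\end{equation}
Let $\Be$ be the Bessel kernel of order two. Then $\Be_{r}(y)=r^{2-N}\Be(y/r)$ is the fundamental solution of $-\Delta+r^{-2}$, and $r^{-2}\Be_{r}$ is a probability density. For $A\subset\rn$ we define
$$
\cp_{r}(A)=\inf\left\{\int_{\rn}f^{*}(g)\,:\ g\geq0,\ \Be_{r}*g\geq1\ \text{on}\ A\right\},\qquad \cp=\cp_{1}.
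$$
These set functions are monotone. They are countably subadditive, as one sees by taking the supremum of the competitors. Any two of them are comparable: this follows from \eqref{d2}, Jensen's inequality, and the bounds
$$
\Be_{r}\leq\Be_{\rho}\leq\Be_{r}+r^{-2}\Be_{r}*\Be_{\rho}\qquad(r<\rho)
$$
given by the resolvent identity.

\begin{lemma}\label{bad}
Let $r>0$. Condition \eqref{C}, written for $\cp_{r}$, fails if and only if there is a compact set $E\subset I$ such that
\begin{equation}\label{E}
\cp(E)>0,\qquad \inf\{\cp(O\cap\Fr):\ O\supset E\ \text{open}\}=0.
\end{equation}
In particular, the condition does not depend on $r$.
\end{lemma}
\begin{proof}
By comparability, \eqref{E} is unchanged if we replace $\cp$ by $\cp_{r}$, and it then contradicts \eqref{C} for $\cp_r$.

Conversely, suppose that $\cp_{r}(O\cap\Fr)<\cp_{r}(O\cap F)$. Choose $g\geq0$ with $\Be_{r}*g\geq1$ on $O\cap\Fr$ and $\int f^{*}(g)<\cp_{r}(O\cap F)$. The set $O\cap F\cap\{\Be_{r}*g<1\}$ lies in $I$, and has positive capacity by subadditivity. Since $\Be_{r}*g$ is lower semicontinuous, this set is a countable union of compact sets on each of which $\sup\Be_{r}*g<1$. So it contains a compact set $E$ of positive capacity on which $\Be_{r}*g\leq1-2a$, for some $a>0$. The sets
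$$
O_{n}=O\cap\{\Be_{r}*\min(g,n)<1-a\}
$$
are open and contain $E$, and $\Be_{r}*(g-n)^{+}\geq a$ on $O_{n}\cap\Fr$. Therefore $\cp_{r}(O_{n}\cap\Fr)\leq a^{-s'}\int_{\{g>n\}}f^{*}(g)\to0$.
\end{proof}

\subsection{Notation and standard tools}
Unless otherwise stated, $C$ and $c$ are positive constants depending only on $N$ and $s$. A \emph{solution} in an open set is a nonnegative $C^{2}$ function satisfying $\Delta u=f(u)$. Sub- and supersolutions are meant in the sense of distributions. We refer to \cite{mvb,po} for the following facts.

By Kato's inequality, $(u-v)^{+}$ is subharmonic if $u$ is a subsolution and $v$ is a supersolution; this gives the comparison principle. Since $f$ is superadditive, a finite sum of solutions is a supersolution. If $u$ is a solution in $B(x,\rho)$ and $t>0$, then $w=(u/t-1)^{+}$ satisfies $\Delta w\geq t^{-1}f(t)w^{s}$. The Keller--Osserman estimate for powers thus gives
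\begin{equation}\label{ko}
u(x)\leq t+Ct\left(\frac{\rho^{2}f(t)}{t}\right)^{-\frac1{s-1}}.
\end{equation}
Hence monotone sequences of solutions converge to solutions. Moreover, every bounded open set has a maximal solution, which blows up on the boundary if the set is smooth.

Given countably many solutions $v_{n}$ in $\Omega$, there is a solution $v$ such that
\begin{equation}\label{sum}
\sup_{n}v_{n}\leq v\leq\sum_{n}v_{n}.
\end{equation}
Indeed, take a smooth exhaustion $\Omega_{j}\subset\subset\Omega$, solve in $\Omega_{j}$ with boundary datum $\max_{n\leq j}v_{n}$, and pass to the increasing limit.

Let $E\subset B$ be compact. Choose finite unions of closed cubes $E^{i}\subset B$ with $E^{i+1}\subset\operatorname{int}E^{i}$ and $\bigcap_i E^{i}=E$. Let $v^{E}_{k,i}\in C(\overline B)$ be equal to $k$ on $E^{i}$, equal to $0$ on $\partial B$, and a solution in $B\setminus E^{i}$. It is at most $k$, and it is a supersolution in $B$. The function
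$$
U_{E}=\lim_{i\to\infty}\lim_{k\to\infty}v^{E}_{k,i}
$$
is the largest solution in $B\setminus E$ vanishing on $\partial B$. We set $U_{\emptyset}=0$.

Suppose that $B'\subset\subset B$ is a ball with maximal solution $W$, and that finitely many compact sets $E_{j}\subset F\cap B$ cover $F\cap\overline{B'}$. Then every solution $u$ in $\Omega$ satisfies
\begin{equation}\label{loc}
u\leq W+\sum_{j}U_{E_{j}}\quad\text{in}\ \Omega\cap B'.
\end{equation}
To see this, compare in $B'\setminus\bigcup_{j}E_{j}^{i}$, where $u$ is bounded, and let $i\to\infty$.

Finally, we call a measure $\mu$ \emph{admissible} if $f(G\mu)\in L^{1}(B)$. In this case the problem $-\Delta u+f(u)=\mu$ in $B$, $u=0$ on $\partial B$, has a unique weak solution $u_{\mu}\geq0$, and
\begin{equation}\label{rep}
u_{\mu}+G(f(u_{\mu}))=G\mu.
\end{equation}
Admissible measures form a convex set. By comparison and by the convexity of $f$, the map $\mu\mapsto u_{\mu}$ is nondecreasing and concave.

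\section{Extremal solutions and the uniqueness result}\label{s3}

From now on $\Omega$ is a bounded domain and $f$ satisfies \eqref{f}.

\begin{definition}
A \emph{large solution} is a solution $u$ in $\Omega$ such that $u(x)\to\infty$ as $x\to y$, for every $y\in\partial\Omega$.
\end{definition}

Let $\uu$ be the maximal solution in $\Omega$. For $k>0$, let $u_{k}$ be the decreasing limit of the solutions in $\Omega_{j}$ with boundary value $k$. It dominates every continuous subsolution which is at most $k$. We set
$$
\lu=\lim_{k\to\infty}u_{k}.
$$

\begin{remark}\label{order}
If $G_{\Omega}$ is the Green operator of $\Omega$, then $k-f(k)G_{\Omega}1\leq u_{k}\leq k$. Therefore $\lu$ blows up at every regular boundary point, and $\lu>0$ by the strong maximum principle. By comparison, every large solution $u$ satisfies $\lu\leq u\leq\uu$. In particular, a large solution exists if and only if $\uu$ is large. Even then $\lu$ need not be large.
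\end{remark}

Our first result is the following.

\begin{theorem}\label{uni}
If \eqref{C} holds, then $\lu=\uu$. In particular, there is at most one large solution.
\end{theorem}

If $I=\emptyset$, then \eqref{C} is trivially true and $\lu$ is large. This gives a statement in which no capacity appears.

\begin{corollary}
If $\Omega$ is regular for the classical Dirichlet problem, then it carries exactly one large solution.
\end{corollary}

\subsection{Barriers from below and capacitary estimates}
We begin with the barriers.

\begin{lemma}\label{barrier}
Let $B$ be a ball, let $x\in\Omega\cap B$, and let $\mu$ be a measure supported in $F\cap B$ whose potential $h=G\mu$ is bounded. Then
$$
h(x)-\int_{B}G_{x}f(h)\leq\lu(x).
$$
\end{lemma}
\begin{proof}
Extended by zero outside $B$, the function $u_{\mu}$ is a bounded continuous subsolution in $\Omega$. Thus $u_{\mu}\leq u_{k}\leq\lu$ for large $k$. On the other hand, \eqref{rep} gives $u_{\mu}\leq h$, and so $u_{\mu}\geq h-G(f(h))$.
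\end{proof}

The next result is the central step. It converts all these lower bounds into a single potential.

\begin{proposition}\label{dual}
Let $B$ be a ball and $x\in\Omega\cap B$. There is a function $g\geq0$ on $B$ such that
$$
\int_{B}G_{x}f^{*}(g)\leq\lu(x)\qquad\text{and}\qquad G(G_{x}g)\geq G_{x}\quad\text{on}\ \Fr\cap B.
$$
\end{proposition}
\begin{proof}
Let $X$ be the set of all $g\geq0$ satisfying the first inequality. It is convex and closed in $L^{1}(B,G_{x}\,dy)$, and it is uniformly integrable because $f^{*}$ is superlinear. Hence $X$ is weakly compact. For a nonzero measure $\nu$ supported in $F\cap B$ and with bounded potential, consider the weakly closed condition
\begin{equation}\label{constr}
\int_{B}G_{x}\,g\,G\nu\geq G\nu(x).
\end{equation}

Take finitely many such measures $\nu_{1},\dots,\nu_{n}$. For $t\in[0,\infty)^{n}$ set
$$
h_{t}=\sum_{i}t_{i}G\nu_{i},\qquad J(t)=h_{t}(x)-\int_{B}G_{x}f(h_{t}).
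$$
The function $J$ is $C^{1}$, and it tends to $-\infty$ at infinity since $f$ is superlinear. At a maximum point $t$ we have $\partial_{i}J\leq0$ for every $i$, and $\sum_i t_{i}\partial_{i}J=0$. Put $g=f'(h_{t})$. The inequalities say that $g$ satisfies \eqref{constr} for $\nu_{1},\dots,\nu_{n}$. The identity says that $\int_B G_{x}gh_{t}=h_{t}(x)$. So, by Lemma \ref{barrier},
$$
\int_{B}G_{x}f^{*}(g)=\int_{B}G_{x}\big(gh_{t}-f(h_{t})\big)=J(t)\leq\lu(x),
$$
that is, $g\in X$.

By compactness, some $g\in X$ satisfies all the conditions \eqref{constr}. Let $p=G(G_{x}g)$, which is superharmonic. By Fubini's theorem, \eqref{constr} reads $\int p\,d\nu\geq\int G_{x}\,d\nu$. Lemma \ref{mono} extends this to every diffuse measure supported in $F\cap B$. The Borel set $F\cap B\cap\{p<G_{x}\}$ is therefore polar, and we conclude by \eqref{fine}.
\end{proof}

For the bound from above we need an Orlicz version of Maz'ya's inequality for nonnegative potentials (see \cite[Section 3.3]{ah} for powers).

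\begin{lemma}\label{maz}
Let $g\geq0$ be bounded, with $\int f^{*}(g)<\infty$. Set $\eta=\Be*g$ and $Q=|\nabla\eta|^{2}/(1+\eta)^{2}$. Then
$$
\int_{\rn}f^{*}(g+\eta+Q)\leq C\int_{\rn}f^{*}(g).
$$
\end{lemma}
\begin{proof}
By \eqref{d2} and Jensen's inequality, it is enough to estimate $\int f^{*}(Q)$. For $\lambda>0$ write $\eta=\eta_{1}+\eta_{2}$, where $\eta_{1}=\Be*\min(g,\lambda)$ and $\eta_{2}=\Be*(g-\lambda)^{+}$. Define $Q_{1}$ and $Q_{2}$ accordingly, so that $Q\leq2Q_{1}+2Q_{2}$.

We have $\eta_{1}\geq0$ and $|\Delta\eta_{1}|\leq\lambda$. Comparing $\eta_{1}$ with its harmonic replacement in $B(y,\rho)$, which is nonnegative, we find $|\nabla\eta_{1}(y)|\leq C(\eta_{1}(y)/\rho+\lambda\rho)$ for every $\rho>0$. Hence $|\nabla\eta_{1}|^{2}\leq C\lambda\eta_{1}$, and $2Q_{1}\leq C_{0}\lambda$ for some $C_{0}=C_0(N)\geq2$.

The function $(g-\lambda)^{+}$ is bounded and integrable. Testing $-\Delta\eta_{2}+\eta_{2}=(g-\lambda)^{+}$ with $\eta_{2}/(1+\eta_{2})$ gives $\int Q_{2}\leq\int(g-\lambda)^{+}$. Altogether,
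$$
\int_{\rn}\left(\frac{Q}{C_{0}}-\lambda\right)^{+}\leq\int_{\rn}(g-\lambda)^{+}\qquad\text{for every}\ \lambda>0.
$$
Integrating in $\lambda$ against the nonnegative measure $(f^{*})''$, we obtain $\int f^{*}(Q/C_{0})\leq\int f^{*}(g)$. The result follows from \eqref{d2}.
\end{proof}

\begin{proposition}\label{upper}
Let $B$ be a ball, let $x\in B$, and let $E\subset B$ be a nonempty compact set with $\dist(E,\{x\}\cup\partial B)\geq2r$. Then
$$
U_{E}(x)\leq C\,\cp_{r}(E)\,\max_{E}G_{x}.
$$
\end{proposition}
\begin{proof}
A dilation replaces $f$ by $r^{2}f$, which satisfies \eqref{f} with the same $s$. It multiplies the capacity by $r^{2-N}$ and the Green function by $r^{N-2}$. So we may take $r=1$.

Let $g\geq 0$ satisfy $\Be*g\geq1$ on $E$ and $\int f^{*}(g)<\infty$. As $E$ is compact, after truncation we may assume that $g$ is bounded and that $\eta=\Be*g>1/2$ on $E$. Choose a smooth function $0\leq\chi\leq1$, equal to $1$ near $E$ and supported in $\{\dist(\cdot,E)<1\}$, with $|\Delta\chi|\leq C$ and $|\nabla\chi|^{2}\leq C\chi$. Fix a smooth nonincreasing $\theta$ with $\theta=1$ on $(-\infty,1/4]$ and $\theta=0$ on $[1/2,\infty)$. Set
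$$
\zeta=\theta(\chi\eta),\qquad \xi=\zeta^{2s'},\qquad H=g+\eta+Q,
$$
with $Q$ as in Lemma \ref{maz}. The function $\xi$ is in $W^{2,m}_{\rm loc}$ for every $m<\infty$. It vanishes near $E$, and it equals $1$ near $x$ and near $\partial B$.

Where $1/4<\chi\eta<1/2$ we have $\eta>1/4$ and $\chi\leq C/(1+\eta)$. On this set, therefore,
$$
|\nabla(\chi\eta)|^{2}\leq C(Q+\eta),\qquad |\nabla\chi||\nabla\eta|\leq C\sqrt{(1+\eta)Q}\leq C(Q+\eta).
$$
Since $\Delta\eta=\eta-g$, it follows that
$$
|\nabla\xi|+|\Delta\xi|\leq C\zeta^{2s'-2}H\quad\text{a.e.}
$$

Let $S=\operatorname{supp}\chi$. On $S$ we have $|\nabla G_{x}|\leq CG_{x}$ and $G_{x}\leq C\max_{E}G_{x}$, by Harnack's inequality. Writing $v=U_{E}$, Green's formula for $\xi v$ gives
$$
v(x)+\int_{B}G_{x}\xi f(v)=\int_{B}v\,(G_{x}\Delta\xi+2\nabla G_{x}\cdot\nabla\xi)\leq C\int_{S}G_{x}\,v\,\zeta^{2s'-2}H.
$$
Where $\zeta>0$, Young's inequality and \eqref{d2} yield
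$$
Cv\,\zeta^{2s'-2}H\leq\xi f(v)+\xi f^{*}(C\zeta^{-2}H)\leq\xi f(v)+C^{s'}f^{*}(H).
$$
Hence $v(x)\leq C\max_{E}G_{x}\int f^{*}(H)$. We conclude by Lemma \ref{maz}, taking the infimum over $g$.
\end{proof}

\section{Proof of Theorem \ref{uni}}\label{s4}

\begin{proof}[Proof of Theorem \ref{uni}]
We first show that $\uu\leq C\lu$, and then remove the constant.

\medskip
{\it Step 1: localization of the dual potential.} Fix $x\in\Omega$ and let $B=B(x,4\rho)$, with $\rho>0$ to be chosen. Let $g$ be given by Proposition \ref{dual}. For $j\geq0$ put $r_{j}=2^{-j}\rho$ and
\begin{gather*}
E_{j}=F\cap\{r_{j}/2\leq|y-x|\leq r_{j}\},\\
O_{j}=\{r_{j}/4<|y-x|<2r_{j}\},\qquad A_{j}=\{r_{j}/8<|y-x|<3r_{j}\}.
\end{gather*}
Let $\gamma_{j}$ be the value of $G_{x}$ on the sphere $|y-x|=r_{j}$. Then $c\gamma_{j}\leq G_{x}\leq C\gamma_{j}$ on $A_{j}$. Moreover, for $y\in O_{j}$ and $z\in B$,
\begin{equation}\label{ker}
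G(y,z)\leq C\gamma_{j}+C\,\Be_{r_{j}/4}(y-z)\,\mathbf{1}_{\{|y-z|<r_{j}/8\}}.
\end{equation}
For $N\geq3$ this follows from $G(y,z)\leq C|y-z|^{2-N}$ and $\gamma_{j}\geq cr_{j}^{2-N}$. For $N=2$ it follows from
$$
2\pi G(y,z)\leq\log\frac{64\rho}{r_{j}}+\log\frac{r_{j}}{8|y-z|},\qquad 2\pi\gamma_{j}=\log\frac{4\rho}{r_{j}}.
$$
We insert \eqref{ker} in the inequality $G_{x}\leq G(G_{x}g)$ and divide by $\gamma_{j}$. This gives $C_{1}=C_{1}(N)\geq1$ such that
\begin{equation}\label{split}
1\leq C_{1}\int_{B}G_{x}g+C_{1}\,\Be_{r_{j}/4}*(g\mathbf{1}_{A_{j}})\quad\text{on}\ O_{j}\cap\Fr.
\end{equation}

We now choose
$$
t=4C_{1}\lu(x),\qquad \rho^{2}=\frac{t}{16\,C_{1}f(t)}.
$$
Since $tg\leq f(t)+f^{*}(g)$ and $\int_{B}G_{x}\leq4\rho^{2}$, we have
$$
\int_{B}G_{x}g\leq\frac{4\rho^{2}f(t)+\lu(x)}{t}=\frac1{2C_{1}}.
$$
By \eqref{split}, the function $2C_{1}g\mathbf{1}_{A_{j}}$ is then a competitor for $\cp_{r_{j}/4}(O_{j}\cap\Fr)$.

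\medskip
{\it Step 2: the estimate $\uu\leq C\lu$.} By \eqref{C}, Lemma \ref{bad} and Step 1,
$$
\cp_{r_{j}/4}(E_{j})\leq\cp_{r_{j}/4}(O_{j}\cap F)=\cp_{r_{j}/4}(O_{j}\cap\Fr)\leq C\int_{A_{j}}f^{*}(g).
$$
The annuli $A_{j}$ have bounded overlap, so Proposition \ref{upper} gives
$$
\sum_{j}U_{E_{j}}(x)\leq C\sum_{j}\gamma_{j}\int_{A_{j}}f^{*}(g)\leq C\int_{B}G_{x}f^{*}(g)\leq C\lu(x).
$$
Only finitely many $E_{j}$ are nonempty, and they cover $F\cap\overline{B(x,\rho)}$. By \eqref{ko} and the choice of $\rho$, the maximal solution $W$ of $B(x,\rho)$ satisfies $W(x)\leq Ct$. Hence \eqref{loc} yields $\uu(x)\leq C_{2}\lu(x)$, with $C_{2}$ independent of $x$.

\medskip
{\it Step 3: conclusion.} Let $a=1/(2C_{2})$ and $w=\lu-a(\uu-\lu)$. Then $w\geq\lu/2$. Since $(1+a)\lu=w+a\uu$, the convexity of $f$ gives
$$
\Delta w=(1+a)f(\lu)-af(\uu)\leq f(w).
$$
So $(u_{k}-w)^{+}$ is a bounded subharmonic function in $\Omega$. By Remark \ref{order} it tends to $0$ at every point of $\partial\Omega\setminus I$. As $I$ is polar, $u_{k}\leq w$. Letting $k\to\infty$ we get $\lu\leq w$, that is, $\uu\leq\lu$.
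\end{proof}

\section{The case in which \eqref{C} fails}\label{s5}

We turn to the converse of Theorem \ref{uni}. Proving $\lu\neq\uu$ is not enough, because $\lu$ may fail to blow up on $I$. We shall restore the blow-up there at an arbitrarily small cost, by a nonlinear counterpart of Evans' theorem on polar sets.

In this section we fix $x_{0}\in\Omega$ and a ball $B$ containing $\{\dist(\cdot,\Omega)\leq3\}$. By Proposition \ref{upper} and the comparability of the capacities, there is $C_{*}$, depending also on $x_{0}$, $\Omega$ and $B$, such that
\begin{equation}\label{small}
U_{L}(x_{0})\leq C_{*}\cp(L)\quad\text{for every compact}\ L\subset F\cap\{\dist(\cdot,\Omega)\leq1\}.
\end{equation}
If $E\subset\partial\Omega$ is a compact polar set and $\mu$ is an admissible measure on $E$, we put
$$
p_{\mu}(y)=\liminf_{B\setminus E\ni x\to y}u_{\mu}(x),\qquad y\in E.
$$
This function is lower semicontinuous in $y$ and concave in $\mu$.

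\begin{lemma}\label{inf}
In this situation, $p_{\mu}=\infty$ $\mu$-a.e.
\end{lemma}
\begin{proof}
Write $u_{\mu}=h-\ell$, with $h=G\mu$ and $\ell=G(f(u_{\mu}))$. The measure $\mu$ is singular with respect to the Lebesgue measure. By Lemma \ref{mono} and differentiation of measures, $\mu$-a.e.\ $y$ satisfies
$$
h(y)=\infty,\qquad \int_{B(y,r)}f(u_{\mu})=o\big(\mu(B(y,r))\big)\quad\text{as}\ r\to0.
$$
Fix such a point, and denote means over $\partial B(y,r)$ by a bar. The mean of a potential $G\sigma$ equals
$$
c_{N}\int_{r}^{1}\sigma(B(y,\tau))\,\tau^{1-N}\,d\tau+O(1).
$$
Hence, as $r\to0$, we have $\bar h(r)\to\infty$, $\bar\ell(r)=o(\bar h(r))$ and $\bar h(r)\leq C\bar h(2r)$. Since $h$ dominates its Poisson integral in $B(y,2r)$, we get $h\geq c\,\bar h(r)$ on $\partial B(y,r)$. Chebyshev's inequality for $\ell$ now shows that, for every $M>0$, the means of $\min(u_{\mu},M)$ tend to $M$.

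The function $\min(u_{\mu},M)-f(M)|x-y|^{2}/(2N)$ is bounded and superharmonic in $B\setminus E$, so it has a superharmonic extension to $B$. The value of the extension at $y$ is the limit of its means, namely $M$. By lower semicontinuity, $p_{\mu}(y)\geq M$.
\end{proof}

\begin{lemma}\label{evans}
Let $E\subset\partial\Omega$ be compact and polar, and let $M,\vare>0$. There are an admissible measure $\mu$ on $E$ and an open set $\omega$ such that
$$
u_{\mu}(x_{0})\leq\vare,\qquad\cp(\omega)\leq\vare,\qquad p_{\mu}>M\ \ \text{on}\ E\setminus\omega.
$$
\end{lemma}
\begin{proof}
Consider the convex set of pairs $(\mu,g)$, where $\mu$ is an admissible measure on $E$ with $G\mu(x_{0})\leq\vare$, and $g\geq0$ satisfies $\int f^{*}(g)\leq\vare$. Let $\mathcal{K}$ be the set of all $\varphi\in C(E)$ such that
$$
\varphi<p_{\mu}+M\,\Be*g\quad\text{on}\ E
$$
for some pair. It is nonempty, open and convex, and it is stable under subtraction of nonnegative continuous functions. It suffices to prove that the constant $2M$ belongs to $\mathcal{K}$, for then we can take $\omega=\{\Be*g>1\}$.

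Suppose that $2M\notin\mathcal{K}$. The Hahn--Banach theorem gives a probability measure $\nu$ on $E$ with $\int\varphi\,d\nu\leq2M$ for all $\varphi\in\mathcal{K}$. By lower semicontinuity,
\begin{equation}\label{hb}
\int_{E}(p_{\mu}+M\,\Be*g)\,d\nu\leq2M\quad\text{for every pair}\ (\mu,g).
\end{equation}
Put $w=\frac{\vare}{2}\Be*\nu$. Taking $\mu=0$, we find $\int gw\leq\vare$ whenever $\int f^{*}(g)\leq\vare$. Scaling $g$ and using the convexity of $f^{*}$, we obtain
$$
\int gw\leq\vare+\int f^{*}(g)\quad\text{for every}\ g\geq0.
$$
The choice $g=f'(\min(w,n))\mathbf{1}_{B}$ gives $\int_{B}f(\min(w,n))\leq\vare$, so $f(w)\in L^{1}(B)$. On $B$ the potential $G\nu$ is bounded by a multiple of $w$. Hence $(t\nu,0)$ is one of our pairs for small $t>0$. But $\int p_{t\nu}\,d\nu=\infty$ by Lemma \ref{inf}, which contradicts \eqref{hb}.
\end{proof}

The last lemma shows that, if \eqref{C} fails, some measures on $I$ are out of the reach of the diffuse ones.

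\begin{lemma}\label{above}
Let $E\subset I$ be a compact set satisfying \eqref{E}, and let $\mu\neq0$ be an admissible measure on $E$. Then $u_{\mu}>\lu$ at some point of $\Omega$.
\end{lemma}
\begin{proof}
Suppose that $u_{\mu}\leq\lu$ in $\Omega$. Let $O$ be open, with $E\subset O\subset\{\dist(\cdot,\Omega)<1\}$. Choose a smooth open set $O'$ with $E\subset O'\subset\subset O$, and let $W$ be its maximal solution. Set
$$
K=F\cap\overline{O'},\qquad v_{k}=\lim_{i\to\infty}v^{K}_{k,i},\qquad v=\lim_{k\to\infty}v_{k}.
$$
Comparison in $O'\setminus K^{i}$ gives $u_{k}\leq v^{K}_{k,i}+W$. Therefore
\begin{equation}\label{vW}
u_{\mu}\leq\lu\leq v+W\quad\text{in}\ O'\cap\Omega,\qquad v=\infty\quad\text{on}\ O'\cap F.
\end{equation}

The function $v_{k}$ is a bounded supersolution in $B$ and a solution outside $K$. So $v_{k}=u_{\sigma}$ a.e., for a measure $\sigma$ on $K$ with bounded potential. Being diffuse, $\sigma$ is the increasing limit of its restrictions $\sigma_{n}$ to compact sets $L_{n}\subset K\setminus I\subset O\cap\Fr$. By \eqref{rep},
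$$
v_{k}(x_{0})\leq u_{\sigma_{n}}(x_{0})+G(\sigma-\sigma_{n})(x_{0})\leq U_{L_{n}}(x_{0})+o(1).
$$
Using \eqref{small}, and letting first $n$ and then $k$ tend to infinity, we get
\begin{equation}\label{vx}
v(x_{0})\leq C_{*}\cp(O\cap\Fr).
\end{equation}

By Kato's inequality the functions $(u_{\mu}-v_{k})^{+}$ are subharmonic in $B\setminus E$ in the sense of distributions. The same is true of their decreasing limit $(u_{\mu}-v)^{+}$. This limit vanishes on $\partial B$ and, by \eqref{vW}, is bounded near the polar set $E$. Hence it is zero a.e. Since $u_\mu$ and $v$ are continuous in $\Omega$, we obtain $u_{\mu}(x_{0})\leq v(x_{0})$.

Now \eqref{vx} and \eqref{E} force $u_{\mu}(x_{0})=0$. By the strong maximum principle $u_{\mu}=0$ in the connected set $B\setminus E$, which is impossible because $\mu\neq0$.
\end{proof}

\begin{theorem}\label{non}
If \eqref{C} fails, then $\lu\neq\uu$, and there is either no large solution or infinitely many.
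\end{theorem}
\begin{proof}
Let $E$ be given by Lemma \ref{bad}, and let $0<\vare<\cp(E)$. Lemma \ref{evans}, with $M=1$, provides an admissible measure $\mu$ on $E$ with $u_{\mu}(x_{0})\leq\vare$. It is nonzero, since $\omega$ cannot contain $E$. By Lemma \ref{above}, $u_{\mu}$ is not below $\lu$. As $u_{\mu}\leq\uu$, we have $\lu\neq\uu$.

Assume now that a large solution exists, so that $\uu$ is large. Write $I$ as an increasing union of compact sets $I_{n}$, $n\geq1$. Apply Lemma \ref{evans} to $I_{n}$, with $n$ and $2^{-n}\vare$ in place of $M$ and $\vare$, and call the result $\mu_{n}$, $\omega_{n}$. The set $Z_{n}=\{y\in I_{n}:p_{\mu_{n}}(y)\leq n\}$ is a compact subset of $\omega_{n}$. So, for some $d_{n}\in(0,1)$,
$$
L_{n}=F\cap\{\dist(\cdot,Z_{n})\leq d_{n}\}\subset\omega_{n},
$$
and $U_{L_{n}}(x_{0})\leq C_{*}2^{-n}\vare$ by \eqref{small}.

If $y\in Z_{n}$, then \eqref{loc} with $B'=B(y,d_{n})$ shows that $\uu-U_{L_{n}}$ is bounded above near $y$. Hence $U_{L_{n}}$ blows up at $y$. It follows that
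$$
\liminf_{\Omega\ni x\to y}\max\big(u_{\mu_{n}}(x),U_{L_{n}}(x)\big)\geq n\quad\text{for every}\ y\in I_{n}.
$$

Apply \eqref{sum} to the family formed by $\lu$, $u_{\mu}$, and all the $u_{\mu_{n}}$ and $U_{L_{n}}$. The resulting solution $u^{\vare}$ blows up on $I$ by the last inequality, and on $\partial\Omega\setminus I$ because $u^{\vare}\geq\lu$. Thus it is large. It differs from $\lu$, since $u^{\vare}\geq u_{\mu}$. By the strong maximum principle and \eqref{sum},
$$
\lu(x_{0})<u^{\vare}(x_{0})\leq\lu(x_{0})+(2+C_{*})\vare.
$$
Letting $\vare\to0$, we obtain infinitely many distinct large solutions.
\end{proof}

\section{Explicit criteria for powers and for the exponential}\label{s6}

We first explain how Bieberbach's equation fits into our framework.

\begin{remark}\label{exp}
Let $f_{0}(t)=e^{2}(t^{+})^{2}/4$ for $t\leq2$, and $f_{0}(t)=e^{t}$ for $t\geq2$. Then $f_{0}$ satisfies \eqref{f} with $s=2$, and $|f_{0}(t)-e^{t}|\leq e^{2}$ on $\mathbb{R}$. Let $\psi\geq0$ be bounded in $\Omega$, with $-\Delta\psi=e^{2}$. If $u$ is a real valued large solution for one of the two nonlinearities, then $u-\psi$ and $u+\psi$ are a subsolution and a supersolution for the other. So the other equation has a large solution at bounded distance from $u$. Large solutions for $f_0$ are nonnegative, by comparison.

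Two large solutions $u,v$ of the same equation with bounded difference coincide. To see this, compare $u$ with the supersolution $(1+\vare)v$ in the case of $f_{0}$, and with $v+\vare(v-\min v)+\log(1+\vare)$ in the case of $e^{t}$. Then let $\vare\to0$ and exchange $u$ and $v$.

The large solutions of the two equations are therefore in bijection. All our statements on their number hold for $\Delta u=e^{u}$, in every dimension, with the capacity associated with $f_{0}$.
\end{remark}

The next result applies to $u^{q}$ if $(N-2)q<N$, and to $e^{u}$ if $N=2$.

\begin{theorem}
Assume that $A=\int_{\rn}f(a\Be)<\infty$ for some $a>0$. Then a large solution exists in every bounded domain. It is unique if and only if the regular boundary points are dense in $\partial\Omega$.
\end{theorem}
\begin{proof}
If $y\in\partial\Omega$, a small multiple $\mu$ of the Dirac mass at $y$ is admissible. By Lemma \ref{inf}, $u_{\mu}$ blows up at $y$, and so does $\uu$. Thus $\uu$ is large.

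Young's inequality and \eqref{d2} give
$$
a\Lambda\,\Be*g\leq A+\Lambda^{s'}\int f^{*}(g)\quad\text{for every}\ \Lambda\geq1.
$$
This shows that points have positive capacity. Applied to $(g-n)^{+}$, it also shows that $\Be*\min(g,n)\to\Be*g$ uniformly whenever $\int f^{*}(g)<\infty$, so that $\Be*g$ is continuous. Hence \eqref{C} holds if and only if $\Fr$ is dense in $F$.

This is certainly the case if the regular points are dense in $\partial\Omega$. If they are not, some ball $B'$ centered on $\partial\Omega$ satisfies $B'\cap\partial\Omega\subset I$. Then $B'\setminus\partial\Omega$ is connected, and so it lies in $\Omega$. Therefore $B'$ meets $F$ but not $\Fr$. We conclude by Theorems \ref{uni} and \ref{non}.
\end{proof}

For the rest of the paper let $f(t)=t^{q}$, with $N\geq3$ and $q\geq N/(N-2)$. By \cite{la}, a large solution exists if and only if
$$
\int_{0}^{1}\frac{C_{2,q'}(F\cap B(y,r))}{r^{N-2}}\,\frac{dr}{r}=\infty\quad\text{for every}\ y\in\partial\Omega.
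$$
Here is the companion test for uniqueness.

\begin{theorem}
Assume that a large solution exists. It is unique if and only if
\begin{equation}\label{W}
\int_{0}^{1}\left(\frac{C_{2,q'}(\Fr\cap B(y,r))}{r^{N-2q'}}\right)^{q-1}\frac{dr}{r}=\infty
\end{equation}
for all $y\in I$ outside a set of zero $C_{2,q'}$-capacity.
\end{theorem}
\begin{proof}
By definition, \eqref{W} says that $\Fr$ is not $(2,q')$-thin at $y$. We use two results from \cite[Chapter 6]{ah}. The points of a set at which that set is $(2,q')$-thin form a set of zero capacity (the Kellogg property). For $g\in L^{q'}$, the potential $\Be*g$ is $(2,q')$-finely continuous outside a set of zero capacity.

If \eqref{C} holds, we may replace $\Fr$ by $F$ in \eqref{W}, and the Kellogg property gives the test. Conversely, assume the test, and let $0\leq g\in L^{q'}$ satisfy $\Be*g\geq1$ on $O\cap\Fr$. By fine continuity, $\Be*g\geq1$ on $O\cap I$ outside a set of zero capacity. Hence $\cp(O\cap F)\leq\int f^{*}(g)$, which proves \eqref{C}. Theorems \ref{uni} and \ref{non} complete the proof.
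\end{proof}

We finish by showing that the uniqueness theorem of \cite{ve} does not extend to any of these exponents.

\begin{proposition}
There is a bounded domain with $\partial\Omega=\partial\overline\Omega$ in which $\Delta u=u^{q}$ has infinitely many large solutions.
\end{proposition}
\begin{proof}
Let $E$ be a closed $(N-2)$-dimensional cube in the open unit ball $B_{0}$, and let $\mu$ be the $(N-2)$-dimensional measure on $E$. The set $E$ is polar. The potentials of $\mu$ are infinite on $E$ and grow at most logarithmically near $E$. In particular $\Be*\mu\in L^{q}$, so that $\cp(E)>0$.

Choose distinct points $x_{i}\in B_{0}\setminus E$ whose set of accumulation points is $E$. Since $2q'\leq N$, the capacity of a ball tends to zero with its radius. So there are disjoint closed balls $K_{i}=\overline{B(x_{i},r_{i})}\subset B_{0}\setminus E$ such that
$$
\sum_{i}\cp(K_{i})<\infty,\qquad\sum_{i}\left(\frac{r_{i}}{\dist(x_{i},E)}\right)^{N-2}<1.
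$$
Then $\Omega=B_{0}\setminus(E\cup\bigcup_{i}K_{i})$ is a domain, and $\partial\Omega=\partial\overline\Omega$.

The superharmonic function $\sum_{i}(r_{i}/|x-x_{i}|)^{N-2}$ is at least $1$ on every $K_{i}$ and is less than $1$ on $E$. By \eqref{fine}, $E\subset I$. All other boundary points are regular. For each $n$, a small enough neighborhood of $E$ meets $\Fr$ only in the balls $K_{i}$ with $i\geq n$. Hence \eqref{E} holds, and \eqref{C} fails.

Finally, take $B$ as in Section \ref{s5}. The function $(G\mu)^{q}$ belongs to $L^{m}(B)$ for every $m<\infty$, so $G\mu-u_{\mu}$ is bounded by \eqref{rep}. Thus $u_{\mu}$ blows up on $E$, and $\uu$ is large. The conclusion follows from Theorem \ref{non}.
\end{proof}

\end{document}
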